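# The sharp regularity and decay thresholds for the electron MHD without resistivity around a uniform magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jeong and Oh proved that the electron MHD equations without resistivity are locally wellposed for nontrapping perturbations of a uniform magnetic field, of any size, in the space $\ell^1H^s$ with $s>7/2$. We lower the threshold to $s>5/2$ and show that this is optimal. For $3/2<s\le 5/2$, there are arbitrarily small perturbations which admit no solution in $L^\infty_tH^s$ on any time interval. The same happens for every $s>3/2$ if $\ell^1H^s$ is replaced by $H^s$. The proof of wellposedness combines bilinear transversality estimates, a cancellation in the Hall term, and a positive commutator argument that is stable under $C^1$ perturbations of the field.

## 1. Introduction

We study the Cauchy problem on $\mathbb R^3$ for the electron magnetohydrodynamics system

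$$\partial_t\mathbf B+\nabla\times((\nabla\times\mathbf B)\times\mathbf B)=0,\qquad \nabla\cdot\mathbf B=0. \tag{E-MHD}$$

It models the magnetic field of a plasma at scales where the Hall effect dominates [Li]. In the absence of resistivity it is a quasilinear dispersive system, with principal symbols $\pm p_{\mathbf B}$, where $p_{\mathbf B}(x,\xi)=(\mathbf B(x)\cdot\xi)|\xi|$. Jeong and Oh showed that it is illposed near $\mathbf B=0$ [JO1, JO3], and locally wellposed for sufficiently regular nontrapping perturbations of the uniform field $\mathbf e_3$ [JO2]. We determine how much regularity and decay the latter result needs.

Write $x=(x',z)$, and let $P_\lambda$, $\lambda=1,2,4,\dots$, be the inhomogeneous Littlewood–Paley projections. For $1\le q\le2$ set

$$\|u\|_{\ell^qH^s}^2=\sum_\lambda\lambda^{2s}\Big(\sum_{j\in\mathbb Z}\|P_\lambda u\|^q_{L^2(j\lambda\le z<(j+1)\lambda)}\Big)^{2/q}.$$

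Then $\ell^2H^s=H^s$, and $\ell^1H^s$ is the space $\ell^1_{\mathcal I}H^s$ of [JO2].

A *ray* of a $C^1$ field $\mathbf B$ is a solution $(x,\omega)\in\mathbb R^3\times\mathbb S^2$ of

$$\dot x=\mathbf B+(\mathbf B\cdot\omega)\omega,\qquad \dot\omega=-(I-\omega\otimes\omega)\nabla_x(\mathbf B\cdot\omega). \tag{1.1}$$

This is the Hamiltonian system of $p_{\mathbf B}$, written for $\omega=\xi/|\xi|$ after a change of time. Its solutions need not be unique. We call $\mathbf B$ *nontrapping* if no ray stays bounded for all $t\in\mathbb R$.

**Theorem 1.1 (Main theorem, simple version).** *Let $s>5/2$, and let $\mathbf B_0\in\mathbf e_3+\ell^1H^s$ be divergence-free and nontrapping. Then the Cauchy problem for (E-MHD) with data $\mathbf B_0$ is locally wellposed.*

The precise version is Theorem 5.1. For $s>7/2$ our hypotheses are equivalent to those of [JO2, Theorem 1.1]; see Remark 4.2. If $|\mathbf B_0-\mathbf e_3|\le1/4$, then $\dot z\ge1/2$ along rays, so small perturbations are nontrapping.

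Neither the exponent $5/2$ nor the $\ell^1$ summation can be relaxed.

**Theorem 1.2 (Nonexistence).** *Suppose that $q=1$ and $3/2<s\le5/2$, or that $1<q\le2$ and $s>3/2$. For every $\epsilon>0$ there is a smooth divergence-free nontrapping field $\mathbf B_0$ with*

$$\|\mathbf B_0-\mathbf e_3\|_{\ell^qH^s}+\|\mathbf B_0-\mathbf e_3\|_{C^1}<\epsilon$$

*for which (E-MHD) has no solution with $\mathbf B-\mathbf e_3\in L^\infty([0,T];H^s)$, for any $T>0$.*

**Remark 1.3.** As in [JO2], uniqueness in Theorem 1.1 is proved in a subspace of $C_t\ell^1H^s$ that encodes local smoothing. We do not prove unconditional uniqueness. The lifespan is locally uniform in the data, but we give no explicit lower bound for it. The nontrapping hypothesis cannot be replaced by $\mathbf B_0\neq0$; see Remark 8.2.

### 1.1. Main ideas

*The threshold.* The frequency of a wave moving along a field line can grow by the exponential of $\int|\nabla\mathbf B|\,dz$. For a perturbation at frequency $\mu$, this integral is bounded by $\mu^{5/2}$ times its $\ell^1L^2$ norm, and tubes of dimensions $\mu^{-1}\times\mu^{-1}\times\mu$ attain the bound. These tubes give Theorem 1.2. The argument of [JO2] takes a supremum in time before integrating in $z$, and spends one more derivative.

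*Bilinear estimates.* We recover that derivative from $L^2_{t,x}$ bounds for products of waves with different group velocities. This does not suffice when three interacting waves share the same velocity. We show that this occurs only when their frequencies form a horizontal equilateral triangle. The symbol of the Hall term vanishes there, which is enough to sum over all scales near this configuration with a logarithmic loss.

*Large data.* The renormalization in [JO2] differentiates the flow of (1.1), which requires $\mathbf B\in C^2$. We use two facts instead. Where $p_{\mathbf B}\ne0$, the conservation of $p_{\mathbf B}$ controls $|\xi|$. Where $p_{\mathbf B}=0$, the bicharacteristics follow field lines and $\xi$ obeys a linear equation. Together they give an almost conserved substitute for $|\xi|$ that is stable under $C^1$ perturbations.

### 1.2. Discussions

**Hall and electron MHD.** For the resistive equations see [CDL]. Without resistivity, [JO2] is to our knowledge the best previous wellposedness result in our setting. We take from it the diagonalization of the system, the idea of truncating the two renormalization symbols monotonically in opposite directions, and the existence of smooth solutions. The illposedness results of [JO1, JO3] use fields that vanish somewhere, whereas those of Theorem 1.2 are uniformly close to $\mathbf e_3$. We follow these papers in testing against wave packets and superposing examples.

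**Quasilinear Schrödinger equations.** The $\ell^1$ spaces and the limiting argument of Section 5 come from Marzuola–Metcalfe–Tataru [MMT1, MMT2]. Their threshold for quadratic interactions corresponds to $s>7/2$ here, as does that of Pineau–Taylor [PT] in the ultrahyperbolic case. For cubic equations with small data, Ifrim–Tataru [IT] gained one derivative by means of bilinear estimates; see [IPT] for the ultrahyperbolic case. From [IT] we borrow the use of interaction functionals, which go back to [CKSTT, PV], and the practice of pairing source terms with all translates of the solution.

**Other ingredients.** The use of escape functions follows Doi [Do]. Our construction of one from approximate orbits is in the spirit of Conley [Co]. The cancellation in the Hall term is familiar from whistler turbulence [GB].

### 1.3. Structure of the paper

Section 2 defines the function spaces, and Section 3 paralinearizes the equation. Section 4 constructs the symbols needed for large data. Section 5 states the main theorem precisely and reduces it to an a priori estimate. Section 6 contains the multilinear estimates, and Section 7 proves the a priori estimate. Section 8 proves Theorem 1.2.

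## 2. Preliminaries

### 2.1. Notation and conventions

The letters $\lambda,\mu,\nu,\Lambda$ denote dyadic numbers $\geq1$. The symbol of $P_1$ is supported in $|\xi|\le2$, and that of $P_\lambda$, $\lambda\geq2$, in $\lambda/2\le|\xi|\le2\lambda$. Spacetime norms and $\iint$ refer to $[0,T]\times\mathbb R^3$ with $T\le1$. A *unit slab* is a set $\{j\le z\le j+1\}$ with $j\in\mathbb Z$. We write $u^y(x)=u(x+y)$. Until Section 8,

$$s>\tfrac52,\qquad \kappa=\tfrac14(s-\tfrac52),\qquad s_0=\tfrac52+2\kappa .$$

We use the notation

$$\mathsf Ag=\int g^y\,dm(y),\qquad \mathsf A(g_1,g_2)=\int g_1^{y_1}g_2^{y_2}\,dm(y_1,y_2).$$

Here $m$ is a probability measure with bounded moments of every order. It may change from line to line, but does not depend on $t$ or on the functions.

Suppose that a symbol $k$ is supported in a ball of radius $\rho\gtrsim1$ and that $|\nabla^nk|\lesssim_n N\rho^{-n}$. Its kernel bounds give

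$$|k(D)u|\lesssim N\,\mathsf A|u|,\qquad |[k(D),g]u|\lesssim N\rho^{-1}\mathsf A(|\nabla g|,|u|). \tag{2.1}$$

If $N=1$ we call $k$ a *bump*. Let $\psi_Q$ be the translates of a bump by a lattice of spacing $\sim\rho$, indexed by their supporting balls $Q$. Then we have the classical bound

$$\sum_Q|\psi_Q(D)u|^2\lesssim\mathsf A|u|^2. \tag{2.2}$$

It follows from Parseval's identity for the periodization of $y\mapsto\check\psi(y)u(x-y)$, and Cauchy–Schwarz.

### 2.2. Frequency blocks

Let $\Pi_\pm(\xi)$ be the orthogonal projections onto the eigenspaces of $i\xi\times$ with eigenvalues $\pm|\xi|$. The group velocity for $\mathbf B=\mathbf e_3$ is

$$v(\xi)=\nabla(\xi_3|\xi|)=|\xi|\mathbf e_3+\frac{\xi_3}{|\xi|}\xi,\qquad |\xi|\le v_3(\xi)\le|v(\xi)|\le2|\xi| .$$

Let $\theta_0$ be a small absolute constant, to be fixed in Section 6. For $\lambda\ge2$, split the symbol of $P_\lambda$ into $O(1)$ real bumps on balls of radius $\theta_0\lambda$ centered in its support.

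A *block* $\alpha$ consists of such a bump $\varphi_\alpha$ and a sign $\iota_\alpha$. We denote its frequency by $\lambda_\alpha$, its ball by $Q_\alpha$, and the center by $\xi_\alpha$. Let $\tilde\varphi_\alpha$ be a bump on $3Q_\alpha$ equal to $1$ on $2Q_\alpha$. Let $r_\lambda(\xi)$ be $\xi|\xi|$ multiplied by a dyadic cutoff equal to $1$ for $\lambda/4\le|\xi|\le4\lambda$. We set

$$\Pi_\alpha=\varphi_\alpha(D)\Pi_{\iota_\alpha}(D),\qquad v_\alpha=\iota_\alpha v(\xi_\alpha),\qquad r_\alpha=\iota_\alpha r_{\lambda_\alpha}.$$

We add a block $\alpha=0$, with $\Pi_0=P_1$, $\lambda_0=1$ and $Q_0=\{|\xi|\le2\}$. On divergence-free fields, $P_\lambda=\sum_{\lambda_\alpha=\lambda}\Pi_\alpha$.

Convolve $\langle z\rangle^{-10}$ with a suitable nonnegative Schwartz function to obtain $\chi\sim\langle z\rangle^{-10}$ with $\int\chi=1$ and $\operatorname{supp}\hat\chi\subset[-\theta_0,\theta_0]$. Put $\chi_{\lambda,j}(x)=\chi(z/\lambda-j)$. Then

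$$\sum_j\chi_{\lambda,j}=1,\quad \sum_j\chi_{\lambda,j}^2\sim1,\quad |\nabla\chi_{\lambda,j}|\lesssim\lambda^{-1}\chi_{\lambda,j},\quad \chi_{\lambda,j}\lesssim\langle y\rangle^{10}\chi_{\lambda,j}^y. \tag{2.3}$$

The first identity is Poisson summation. The last bound lets us move these weights inside $\mathsf A$.

### 2.3. Function spaces

Define

$$\|u\|_{LE}=\sup_{z_0}\|u\|_{L^2L^2(|z-z_0|\le1)},\qquad \|a\|_{\mathcal G}=\int_{\mathbb R}\|a\|_{L^\infty L^\infty(|z-z_0|\le1)}\,dz_0 .$$

**Definition 2.1.** Let $\alpha\ne0$ and $\lambda=\lambda_\alpha$. A *wave of type $\alpha$* is a function $u\in W^{1,1}_tL^2_x$ with Fourier support in $2Q_\alpha$, together with a real vector field $a\in\mathcal G$ with $\nabla a\in L^\infty$. Its *source* is

$$f=\partial_tu+i(\mathbf e_3+a)\cdot r_\alpha(D)u,$$

and its *size* is

$$(1+\|a\|_{\mathcal G})\Big(\|u\|^2_{L^\infty L^2}+\lambda\|u\|_{LE}^2+\sup_y\iint\big(|f||u^y|+\lambda|\nabla a||u^y|^2\big)\Big)^{1/2}.$$

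The norm $\|u\|_{X_\alpha}$ is the infimum of the total size over all representations of $u$ as a countable sum of waves of type $\alpha$. For $\alpha=0$ we use the $C_tL^2$ norm on functions with Fourier support in $2Q_0$. Finally,

$$\|f\|_{Y_\alpha}=\sup\Big\{\iint|f||u|:\ \|u\|_{X_\alpha}\le1\Big\}\le\|f\|_{L^1L^2}.$$

Both norms are translation invariant, and the second is monotone in $|f|$. For divergence-free $u$ put

$$\|u\|_\alpha=\sum_j\|\chi_{\lambda_\alpha,j}\Pi_\alpha u\|_{X_\alpha},\qquad \|u\|_{X^\sigma}^2=\sum_\alpha\lambda_\alpha^{2\sigma}\|u\|_\alpha^2 .$$

We also write $\|f\|_\alpha^*=\sum_j\|\chi_{\lambda_\alpha,j}f\|_{Y_\alpha}$.

The space $X^\sigma$ is a Banach space and embeds in $C_t\ell^1H^\sigma$. By (2.3),

$$|\Pi_\alpha u|\lesssim\sum_j\chi_{\lambda_\alpha,j}\,|\chi_{\lambda_\alpha,j}\Pi_\alpha u| . \tag{2.4}$$

Since $\|\chi_{\lambda,j}\|_{\mathcal G}\sim\lambda$, Bernstein's inequality yields

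$$\sum_\alpha\|\Pi_\alpha u\|_{\mathcal G}\lesssim\sum_\alpha\lambda_\alpha^{5/2}\|u\|_\alpha\lesssim\|u\|_{X^{s_0}}. \tag{2.5}$$

If $u$ has Fourier support in $2Q_\alpha$, the choice $a=0$ gives

$$\|u\|_{X_\alpha}\lesssim(1+\lambda_\alpha^2T)\big(\|u(0)\|_{L^2}+\|\partial_tu\|_{L^1L^2}\big). \tag{2.6}$$

A wave can be extended past $T$ by $u(t)=u(T)$ and $a=0$. Hence, for $0\le T'-T\le\lambda_\alpha^{-2}$,

$$\|u\|_{X_\alpha[0,T']}\lesssim\|u\|_{X_\alpha[0,T]}+\|\partial_tu\|_{L^1([T,T'];L^2)}. \tag{2.7}$$

## 3. Reformulation of (E-MHD)

For divergence-free fields define the symmetric form

$$\mathcal N(u,u')=\nabla\times\big((\nabla\times u)\times u'+(\nabla\times u')\times u\big)=\nabla\times\nabla\cdot(u\otimes u'+u'\otimes u).$$

For $b=\mathbf B-\mathbf e_3$, the system (E-MHD) becomes

$$\partial_tb+\partial_z\nabla\times b+\tfrac12\mathcal N(b,b)=0. \tag{3.1}$$

The divergence form of $\mathcal N$ gives

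$$|\Pi_\alpha\mathcal N(u,u')|\lesssim\lambda_\alpha^2\,\mathsf A(|u||u'|). \tag{3.2}$$

We estimate solutions and their differences together. Call $(b,u)$ an *admissible pair* in either of the following cases:

- (I) $b\in X^{s_0}$ solves (3.1), and $u=b$.
- (II) $b=\frac12(b'+b'')$ and $u=b'-b''$, where $b',b''\in X^{s_0}$ solve (3.1).

In case (II), $\partial_tu+\partial_z\nabla\times u+\mathcal N(b,u)=0$. In both cases, (3.2) and (2.5) imply

$$\sum_j\|\chi_{\lambda_\alpha,j}\Pi_\alpha\partial_tu\|_{L^\infty L^2}\lesssim\lambda_\alpha^2(1+\|b\|_{X^{s_0}})\|u\|_{X^0}. \tag{3.3}$$

Together with (2.6), this controls any bounded range of frequencies for a short time.

Now let $\lambda=\lambda_\alpha\ge2^{20}$, and write $P_{\ll\lambda}=P_{\le2^{-20}\lambda}$. Let $a$ be a divergence-free field in the range of $P_{\ll\lambda}$. The identity

$$\mathcal N(a,u)=a\cdot\nabla(\nabla\times u)-(\nabla\times u)\cdot\nabla a+\nabla\times((\nabla\times a)\times u) \tag{3.4}$$

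and (2.1) show that $\mathcal C_\alpha(a,u):=\Pi_\alpha\mathcal N(a,u)-ia\cdot r_\alpha(D)\Pi_\alpha u$ satisfies

$$|\mathcal C_\alpha(a,u)|\lesssim\lambda\sum_{\lambda/8\le\lambda_\beta\le8\lambda}\mathsf A(|\nabla a|,|\Pi_\beta u|). \tag{3.5}$$

With $a_\lambda=P_{\ll\lambda}b$, an admissible pair therefore solves the paralinearized system

$$\big(\partial_t+i(\mathbf e_3+a_\lambda)\cdot r_\alpha(D)\big)\Pi_\alpha u=-\mathcal C_\alpha(a_\lambda,u)+F_\alpha. \tag{3.6}$$

Here $F_\alpha=-\frac12\Pi_\alpha\mathcal N(b-a_\lambda,b-a_\lambda)$ in case (I), and $F_\alpha=-\Pi_\alpha\mathcal N(b-a_\lambda,u)$ in case (II).

## 4. Analysis of bicharacteristics

Fix a divergence-free nontrapping field $\mathbf B_*=\mathbf e_3+b_*$ with $b_*\in\ell^1H^s$. From now on constants may depend on $b_*$. Put

$$\bar b_\nu=P_{\le\nu}b_*,\qquad\bar{\mathbf B}_\nu=\mathbf e_3+\bar b_\nu .$$

Both $b_*$ and $\nabla b_*$ are continuous and vanish at infinity, and $\bar b_\nu\to b_*$ in $C^1$.

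Bernstein's inequality in $x'$, followed by Cauchy–Schwarz on intervals of length $\lambda$, gives

$$\|\nabla P_\lambda b_*\|_{L^1_zL^\infty_{x'}}\lesssim\lambda^{5/2-s}.$$

So $G(z)=\sup_{x'}|\nabla b_*|$ lies in $L^1\cap L^\infty$, and

$$|\nabla\bar{\mathbf B}_\nu|\le G_\nu(z),\qquad G_\nu:=C\nu\langle\nu\,\cdot\rangle^{-2}*G . \tag{4.1}$$

Each $G_\nu$ has bounded derivatives of all orders. The family $(G_\nu)$ is bounded in $L^1\cap L^\infty$, and $\int_{|z|>R}G_\nu\to0$ as $R\to\infty$, uniformly in $\nu$.

### 4.1. Stability of nontrapping and an escape function

For a field $\mathbf B$ let

$$H=|\xi|^{-1}\{p_{\mathbf B},\cdot\},\qquad\{p,q\}=\nabla_\xi p\cdot\nabla_xq-\nabla_xp\cdot\nabla_\xi q .$$

On functions of $(x,\omega)$, the operator $H$ is the vector field in (1.1).

**Lemma 4.1.** *There are a $C^1$ neighborhood $\mathcal V$ of $\mathbf B_*$ and a ball $\mathcal K\subset\mathbb R^3$ with the following properties.*

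1. *The rays of every $\mathbf B\in\mathcal V$ satisfy $\dot z\ge1/4$ outside $\mathcal K$. A ray segment with both ends in $\{|z|\le R\}$ has duration at most some $L(R)$, independent of $\mathbf B$. In particular, $\mathbf B$ is nontrapping.*
2. *For every $R$ there is a smooth function $f(x,\omega)$, bounded with all its derivatives, such that $Hf\ge\mathbf 1_{|z|\le R}$ for all $\mathbf B\in\mathcal V$.*

*Proof.* Let $V$ be the vector field (1.1) for $\mathbf B_*$. It is bounded and uniformly continuous. An *$\epsilon$-ray* is a Lipschitz curve $\gamma$ with $|\dot\gamma-V(\gamma)|\le\epsilon$ almost everywhere.

Choose a closed ball $\mathcal K$ outside which $|b_*|\le1/4$. For $\epsilon\le1/4$, every $\epsilon$-ray has $\dot z\ge1/4$ outside $\mathcal K$. An excursion that leaves $\mathcal K$ and returns therefore has bounded duration. Hence $\epsilon$-rays with both ends in $\mathcal K$ stay in a fixed ball.

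If there were arbitrarily long such curves for every $\epsilon$, the Arzelà–Ascoli theorem would give a bounded complete ray of $\mathbf B_*$. So their duration is bounded for some $\epsilon=\epsilon_0$. Before the first and after the last visit to $\mathcal K$ we have $\dot z\geq1/4$. This proves (1) for all $\epsilon_0$-rays. Choose $\mathcal V$ so that the rays of its members are $\epsilon_0/2$-rays.

For (2), take $0\le\phi\in C_c(\mathbb R)$ with $\phi=1$ on $[-R-1,R+1]$. Let $f_0(x,\omega)$ be the supremum of $\int\phi(z)\,dt$ over $\epsilon_0$-rays ending at $(x,\omega)$. It is bounded by (1). It is Borel, because the supremum over curves of a fixed duration is upper semicontinuous. By concatenation, the increase of $f_0$ along any $\epsilon_0$-ray is at least $\int\phi(z)\,dt$.

The group $\mathbb R^3\times SO(3)$ acts by translating $x$ and rotating $\omega$. Elements near the identity map $\epsilon_0/2$-rays to $\epsilon_0$-rays. Averaging $f_0$ over such elements with a smooth density gives $f$. ∎

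**Remark 4.2.** A zero of $\mathbf B$ carries a ray with constant $x$, so nontrapping fields do not vanish. By Lemma 4.1 and $G\in L^1$, every ray of $\mathbf B_*$ has $z\to+\infty$ and $\int|\nabla\mathbf B_*|\,dt<\infty$. Thus $|\xi|$ stays comparable to its initial value, and bicharacteristics are global and escape. Conversely, a bounded ray of a nonvanishing field gives a nonconstant bicharacteristic that does not escape. For $s>7/2$, our definition is therefore equivalent to the nondegeneracy and nontrapping assumptions of [JO2].

### 4.2. Monotone symbols

**Proposition 4.3.** *Let $\sigma\ge0$ and $R_0,C_*\ge1$. For all large $\nu$ there are smooth positive symbols $q_\pm$, homogeneous of degree $2\sigma$ in $\xi$, such that, with $p=p_{\bar{\mathbf B}_\nu}$,*

$$\mp\{p,q_\pm\}\ge C_*|q_+-q_-|\,|\nabla\bar{\mathbf B}_\nu|\,|\xi|+\mathbf 1_{|z|\le R_0+1}|\xi|^{2\sigma+1}. \tag{4.2}$$

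*All derivatives of $q_\pm$ are bounded on $\{|\xi|=1\}$. Those containing at most one $x$-derivative are bounded uniformly in $\nu$.*

*Proof.* Here $H$ refers to $\bar{\mathbf B}_\nu\in\mathcal V$. Field lines are the projections of the rays with $\bar{\mathbf B}_\nu\cdot\omega=0$. By Lemma 4.1 and (4.1), $\int|\nabla\bar{\mathbf B}_\nu|\,dt\le A_0$ along all field lines, with $A_0$ independent of $\nu$.

*Step 1: An increasing function.* Choose $N$ so that, for positive numbers $q_\pm$ and $0\le\vartheta\le1$,

$$|\log(q_+/q_-)|\le(4\sigma A_0+4)\vartheta\quad\Longrightarrow\quad C_*|q_+-q_-|\le N\vartheta\min q_\pm . \tag{4.3}$$

Take $R\ge R_0+1$ with $\mathcal K\subset\{|z|<R\}$ and $4(N+2\sigma)\int_{|z|>R}G_\nu\le1$ for all $\nu$. Let $\zeta(z)$ be smooth and nonincreasing in $|z|$, equal to $1$ for $|z|\le R$ and to $0$ for $|z|\ge R+1$. Let $f$ be given by Lemma 4.1 for $R+1$. Set

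$$h_1=\exp\Big(\big(1+N\sup_\nu\|G_\nu\|_{L^\infty}\big)(f-\sup f)\Big),\qquad h_2=4(N+2\sigma)\int_0^z(1-\zeta)G_\nu .$$

Then $0<\inf h_1\le h_1\le1$ and $|h_2|\le1-\zeta$. With $\vartheta=\zeta h_1+1-\zeta$, we have

$$H(h_1+h_2)\ge\zeta h_1+N\vartheta G_\nu+2\sigma(1-\zeta)G_\nu. \tag{4.4}$$

Let $\epsilon=(\inf h_1)/(4\sigma+1)$.

*Step 2: A frequency that is almost conserved where $p=0$.* Let $(X,\Xi)(t;x,\xi)$ be the Hamiltonian flow of $\bar{\mathbf B}_{\nu'}\cdot\xi$, and put $g(x,\xi)=|\Xi(-L;x,\xi)|$. The parameters $L$ and $\nu'$ are chosen below. Since $X$ is a field line and $\Xi$ solves a linear equation,

$$|\log(g/|\xi|)|\le A_0,\qquad |\{\bar{\mathbf B}_{\nu'}\cdot\xi,\log g\}|\le|\nabla\bar{\mathbf B}_{\nu'}(X(-L))| .$$

By Lemma 4.1 we can fix $L$, independently of large $\nu'$, so that the last quantity is at most $\epsilon/4$ for $|z|\le R+1$.

We have $|\nabla_x\log g|\lesssim_L\nu'$ and $|\xi||\nabla_\xi\log g|\lesssim1$. For $\nu\ge\nu'$,

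$$\nu'\|\bar b_\nu-\bar b_{\nu'}\|_{L^\infty}+\|\nabla(\bar b_\nu-\bar b_{\nu'})\|_{L^\infty}\lesssim(\nu')^{-4\kappa}.$$

We can thus fix $\nu'$ so that $|\{\bar{\mathbf B}_\nu\cdot\xi,\log g\}|\le\epsilon/2$ for $|z|\le R+1$ and all $\nu\ge\nu'$. By the Leibniz rule,

$$|H\log g|\le\epsilon/2+C_g|p|/|\xi|^2\qquad\text{for }|z|\le R+1. \tag{4.5}$$

*Step 3: Truncation and combination with $p$.* Define

$$\log g_\pm=\zeta\log g+(1-\zeta)\log|\xi|\mp A_0\operatorname{sgn}(z)(1-\zeta),\qquad W_\pm=(\delta^2g_\pm^4+p^2)^{1/4}.$$

The terms of $\pm H\log g_\pm$ that contain $\zeta'$ add up to

$$(Hz)\big(\pm\zeta'\log(g/|\xi|)-A_0|\zeta'|\big)\le0 .$$

Also $|H\log|\xi||\le G_\nu$. Since $Hp=0$,

$$H\log W_\pm=\frac{\delta^2g_\pm^4}{W_\pm^4}H\log g_\pm,\qquad\text{and}\qquad\frac{\delta^2g_\pm^4|p|}{W_\pm^4}\le\delta g_\pm^2 .$$

By (4.5), a sufficiently small $\delta>0$, independent of $\nu$, gives

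$$\pm H\log W_\pm\le\epsilon\zeta+(1-\zeta)G_\nu,\qquad|\log(W_+/W_-)|\le2A_0(1-\zeta). \tag{4.6}$$

*Step 4: Conclusion.* Let $q_\pm=W_\pm^{2\sigma}e^{\mp(h_1+h_2)}$. Then (4.3) applies, and (4.4) and (4.6) give

$$\mp Hq_\pm-C_*|q_+-q_-|G_\nu\ge q_\pm\zeta(h_1-2\sigma\epsilon)\gtrsim\zeta|\xi|^{2\sigma}.$$

Multiplying $q_\pm$ by a common constant proves (4.2). The symbols depend on $\nu$ only through $p$ and $h_2$, which are uniformly Lipschitz in $x$. This gives the derivative bounds. ∎

## 5. Precise formulation and proof of the main theorem

### 5.1. Precise formulation

All data in this section are real and divergence-free.

**Theorem 5.1 (Main theorem).** *Let $s>5/2$, and let $\mathbf e_3+b_*$ be nontrapping with $b_*\in\ell^1H^s$. There are $T>0$ and a neighborhood $\mathcal U$ of $b_*$ in $\ell^1H^s$ such that the following hold.*

1. **Existence and uniqueness.** *Every $b_0\in\mathcal U$ is the initial value of a unique solution $b\in X^s[0,T]$ of (3.1). The field $\mathbf e_3+b(t)$ remains nontrapping.*
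2. **Continuous dependence.** *The map $b_0\mapsto b$ is continuous from $\mathcal U$ to $X^s\subset C([0,T];\ell^1H^s)$.*
3. **Weak Lipschitz dependence.** *Two such solutions satisfy $\|b'-b''\|_{X^0}\lesssim\|b'_0-b''_0\|_{\ell^1H^0}$.*
4. **Persistence of regularity.** *If also $b_0\in\ell^1H^\sigma$ with $\sigma>s$, then $b\in C([0,T];\ell^1H^\sigma)$.*

### 5.2. The a priori estimate and smooth solutions

The following proposition is proved in Section 7.

**Proposition 5.2.** *Let $\sigma\ge0$. For every sufficiently large $\nu$ there are $0<T_\nu\le\nu^{-2}$ and $C_\nu$ with the following property. Let $(b,u)$ be an admissible pair on $[0,T]$, with $T\le T_\nu$, $u\in X^\sigma\cap C_tH^{\sigma+2}$, and*

$$\|b-\bar b_\nu\|_{X^{s_0}}\le\nu^{-\kappa}. \tag{5.1}$$

*Then $\|u\|_{X^\sigma}\le C_\nu\|u(0)\|_{\ell^1H^\sigma}$.*

Call a datum *smooth* if it lies in every $\ell^1H^N$. Call a solution *smooth* if $b,\partial_tb\in L^\infty_t\ell^1H^N$ for every $N$. By (2.6), smooth solutions lie in every $X^\sigma$. We use the following result; see [JO2, Theorem 5.1, Corollary 4.6, Propositions 4.8 and 5.5].

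**Theorem A (Jeong–Oh).** *If $\mathbf e_3+b_1$ is nontrapping and $b_1\in\ell^1H^4$, then all smooth data in some $\ell^1H^4$ neighborhood of $b_1$ have unique smooth solutions on a common time interval.*

### 5.3. Proof of Theorem 5.1

Fix $s_1\ge\max(s+1,5)$. Take $\nu$ so large that Proposition 5.2 applies for $\sigma=0,s,s_1$. We also require that (5.1) keep $\mathbf e_3+b(t)$ in a closed $C^1$ ball contained in $\mathcal V$.

*Step 1: Verification of (5.1).* Let $b$ be a solution with $\|b\|_{X^s}\le K$. Let $\Lambda\ge8\nu$ and $T\le\Lambda^{-2}$. For $\lambda_\alpha\le\Lambda$ use (2.6) and (3.3), and for $\lambda_\alpha>\Lambda$ use the $X^s$ bound. This gives

$$\|b-\bar b_\nu\|_{X^{s_0}}\le C\|b(0)-b_*\|_{\ell^1H^s}+C\nu^{-2\kappa}+K\Lambda^{-2\kappa}+C_{K,\Lambda}T .$$

After enlarging $\nu$, we obtain $\varrho\in(0,1)$ such that (5.1) holds whenever $\|b(0)-b_*\|_{\ell^1H^s}\le\varrho$ and $T\le T(K)$. We may assume $T(K)\le T_\nu$. Note that (5.1) is preserved under averaging two solutions.

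*Step 2: Uniform lifespan for smooth data.* Let $b$ be the maximal smooth solution with a smooth datum within distance $\varrho$ of $b_*$. By (2.6) and (2.7),

$$\limsup_{t\to0}\|b\|_{X^s[0,t]}\le C\|b(0)\|_{\ell^1H^s},\qquad\|b\|_{X^s[0,t']}\le C\|b\|_{X^s[0,t]}+o(1).$$

The second bound holds as $t'-t\downarrow0$, uniformly on compact parts of the lifespan.

Choose $K\gg C(1+C_\nu)(1+\|b_*\|_{\ell^1H^s})$ and $T=T(K)$. For $t\le T$, Step 1 and Proposition 5.2 improve the bound $\|b\|_{X^s[0,t]}\le K$ to $K/(2C)$. By continuous induction, this bound and (5.1) hold for all $t\le T$ in the lifespan.

Proposition 5.2 with $\sigma=s_1$ then bounds $b$ in $X^{s_1}$. If the lifespan ended at $T^*\le T$, this bound and (3.3) would make $b(t)$ converge in $\ell^1H^4$ as $t\to T^*$. The limiting field is nontrapping, so Theorem A would extend $b$ past $T^*$. Hence $b$ exists on $[0,T]$.

*Step 3: Rough data and continuous dependence.* Choose $\mathcal U$ and $\mu_0$ so that $\|P_{\le\mu}b_0-b_*\|_{\ell^1H^s}\le\varrho$ for $b_0\in\mathcal U$ and $\mu\ge\mu_0$. Let $b_\mu$ be the solution with datum $P_{\le\mu}b_0$.

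Suppose that $b_0\in\ell^1H^\sigma$ with $s\le\sigma\le s_1-1$, and define the square-summable sequence

$$c_\mu=\sum_\lambda\min(\lambda/\mu,\mu/\lambda)\,\|P_\lambda b_0\|_{\ell^1H^\sigma}.$$

Proposition 5.2, in cases (II) and (I) respectively, gives

$$\|b_{2\mu}-b_\mu\|_{X^0}\lesssim\mu^{-\sigma}c_\mu,\qquad\|b_{2\mu}\|_{X^{s_1}}+\|b_\mu\|_{X^{s_1}}\lesssim\mu^{s_1-\sigma}c_\mu .$$

By Schur's test, $b_\mu$ converges in $X^\sigma$ to a solution $b$, and

$$\|b-b_\mu\|_{X^\sigma}^2\lesssim\sum_{\mu'\ge\mu}c_{\mu'}^2 .$$

The limit satisfies (5.1), so it is nontrapping and (3) follows from Proposition 5.2.

For fixed $\mu$, the map $b_0\mapsto b_\mu$ is continuous into $X^s$, by interpolation between $X^0$ and $X^{s_1}$. For $\sigma=s$, the tail above tends to zero uniformly on compact subsets of $\mathcal U$. This proves (2).

*Step 4: Uniqueness and persistence of regularity.* Suppose that another $X^s$ solution agrees with $b$ at time $t_0$. Apply Step 1 and Proposition 5.2 with $b_*=b(t_0)$ and with $K$ a bound for both solutions. They then agree for a short time after $t_0$. Hence they agree on $[0,T]$.

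For (4), run Steps 1–3 with $s_1\ge\sigma+1$ around each point of the compact set $b([0,T])$. Finitely many of the resulting neighborhoods cover this set. By uniqueness, $\ell^1H^\sigma$ regularity propagates in time steps of a fixed length. ∎

## 6. Linear and multilinear estimates

### 6.1. The interaction estimate

A *packet* is a function $U\in W^{1,1}_tL^2_x$ with Fourier support in a ball $B(\xi_*,\rho)$, where $\lambda/3\le|\xi_*|\le3\lambda$ and $1\lesssim\rho\le\lambda/100$, which solves

$$\partial_tU\pm i(\mathbf e_3+a)\cdot r_\lambda(D)U=F .$$

Here $a$ is real, bounded and Lipschitz in $x$. The *velocity* of the packet is $v_*=\pm v(\xi_*)$.

**Lemma 6.1.** *There is an absolute constant $C_0$ such that, for every packet and every bounded real Lipschitz function $\phi(x)$,*

$$\Big|\frac d{dt}\int\phi|U|^2-\int(v_*\cdot\nabla\phi)|U|^2\Big|\le C_0\int\big(\rho|\nabla\phi|+\lambda|\nabla(\phi a)|\big)\mathsf A|U|^2+2\int|\phi||F||U| .$$

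*Proof.* For a real function $g$ and a real symbol $k$,

$$-2\operatorname{Re}\langle igk(D)U,U\rangle=\langle i[k(D),g]U,U\rangle .$$

For the term containing $a$, apply this identity and (2.1) with $g=\phi a$ and $k=\pm r_\lambda$.

On the Fourier support of $U$ we can write

$$\pm\xi_3|\xi|=\text{const}+v_*\cdot\xi+k(\xi),$$

where $k$ is $\rho^2$ times a real bump on $B(\xi_*,2\rho)$. The linear part gives the main term, and (2.1) bounds the contribution of $k$. ∎

To a packet we associate

$$m(t)=\|U(t)\|_{L^2}^2,\qquad n(t)=\int\big(|F||U|+\lambda|\nabla a|\,\mathsf A|U|^2\big)\,dx,$$

with $\mathsf A$ as in Lemma 6.1.

**Lemma 6.2.** *Let $U_1,U_2$ be packets whose velocities are at distance $d$. Suppose that $\rho_k+\lambda_k\|a_k\|_{L^\infty}\le d/(4C_0)$ for $k=1,2$. Then*

$$\sup_y\iint|U_1|^2|U_2^y|^2\lesssim\frac{\min(\rho_1,\rho_2)^2}{d}\,\mathcal M,$$

*where*

$$\mathcal M=(m_1m_2)(0)+(m_1m_2)(T)+\int_0^T(m_1n_2+m_2n_1)\,dt .$$

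*Proof.* Let $e$ be the unit vector in the direction of the velocity of $U_1$ minus that of $U_2$. Let $M_k(t,l)$ be the integral of $|U_k|^2$ over the plane $e\cdot x=l$. By Bernstein's inequality,

$$J=\sup_{l_0}\int_0^T\!\!\int M_1(t,l+l_0)M_2(t,l)\,dl\,dt<\infty .$$

Consider the interaction functional

$$I(t)=\int_{e\cdot(x_1-x_2)>l_0}|U_1(t,x_1)|^2|U_2(t,x_2)|^2\,dx_1dx_2\le m_1m_2 .$$

Differentiate it by applying Lemma 6.1 to each factor, with $\phi$ a primitive of the planar density of the other factor. The main terms add up to $d\int M_1(t,l+l_0)M_2(t,l)\,dl$.

After integration in time, the errors containing $\nabla\phi$ are at most $dJ/2$. The other errors are $O(\mathcal M)$. Taking the supremum in $l_0$ gives $dJ\lesssim\mathcal M$.

Finally, Bernstein's inequality on planes gives $|U_k|^2\lesssim\rho_k^2M_k(t,e\cdot x)$. We use this for the packet with the smaller radius. ∎

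The coefficient of a wave need not be small. We make it small by removing a few slabs.

**Lemma 6.3.** *Let $u$ be a wave of type $\alpha$ and size $1$, with coefficient $a$. Let $\lambda=\lambda_\alpha$, $1\lesssim\rho\le\lambda/100$ and $\theta=\rho/\lambda$. There is a function $0\le\zeta(z)\le1$, equal to $1$ outside a union $\Omega$ of $O(\theta^{-1}(1+\|a\|_{\mathcal G}))$ unit slabs, with the following property.*

*Take $N$ bumps $\psi_Q$ as in (2.2), on balls of radius $\rho$ meeting $3Q_\alpha$. Then $U_Q=\psi_Q(D)(\zeta u)$ are packets with coefficient bounded by $\theta$, and*

$$\sum_Qm_Q(t)\lesssim1,\qquad\sum_Q\int_0^Tn_Q\,dt\lesssim N+N^{1/2}\theta^{-1}. \tag{6.1}$$

*Proof.* There are at most $\theta^{-1}\|a\|_{\mathcal G}$ unit slabs on which $\sup|a|>\theta$. Let $D(z)$ be the distance to their union, and let $\Omega=\{D\le2\}$. Put

$$\tilde a=\min(D,1)\,a,\qquad\zeta=\min((D-1)_+,1).$$

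Then $|\tilde a|\le\theta$, $\zeta a=\zeta\tilde a$ and $|\nabla\tilde a|\le|\nabla a|+\theta\mathbf 1_\Omega$.

Write $\psi_Q$ and $r_\alpha$ also for the corresponding multipliers. With coefficient $\tilde a$, the source of $U_Q$ is

$$F_Q=\psi_Q\zeta f-i\psi_Q(\mathbf e_3+\tilde a)\cdot[\zeta,r_\alpha]u-i[\psi_Q,\tilde a]\cdot r_\alpha\zeta u .$$

By (2.1), with averages independent of $Q$,

$$|F_Q|\lesssim\mathsf A|f|+\lambda\,\mathsf A(w,|u|),\qquad w=\mathbf 1_\Omega+\theta^{-1}|\nabla a| .$$

Definition 2.1 gives $\lambda\iint w|u^y|^2\lesssim\theta^{-1}$ for all $y$.

Since $|U_Q|\lesssim\mathsf A|u|$, the terms of $\int n_Q\,dt$ coming from $\mathsf A|f|$ and from $|\nabla\tilde a|\le\theta w$ are $O(1)$ for each $Q$. For the remaining term, (2.2) gives

$$\sum_Q|U_Q|\lesssim N^{1/2}(\mathsf A|u|^2)^{1/2},$$

and Cauchy–Schwarz bounds its total by $N^{1/2}\theta^{-1}$. The bound on $\sum m_Q$ also follows from (2.2). ∎

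### 6.2. Transversal interactions

**Lemma 6.4.** *There is an absolute constant $c_1>0$ such that the following holds for all small $\theta_0$. Let $\alpha,\beta,\gamma\ne0$ have frequencies within a factor $2^{10}$ of each other, and suppose that $Q_\beta+Q_\gamma$ meets $Q_\alpha$. Then one of the following holds.*

1. *Two of $v_\alpha,v_\beta,v_\gamma$ differ by at least $c_1\max(\lambda_\alpha,\lambda_\beta,\lambda_\gamma)$.*
2. *We have $\iota_\beta=\iota_\gamma$, and every $(\xi,\eta)\in4Q_\beta\times4Q_\gamma$ lies within $10^{-3}|\xi|$ of a pair of horizontal vectors $(\xi_0,\eta_0)$ with $|\xi_0|=|\eta_0|=|\xi_0+\eta_0|$.*

*Proof.* Since $v_3>0$, equal velocities force equal signs. By homogeneity and compactness, it suffices to show that if

$$v(\xi)=v(\eta)=v(\xi+\eta)=V$$

for nonzero vectors, then they are horizontal and of equal length.

If $v(\xi)=V$ and $k=|\xi|$, then $V-k\mathbf e_3=\xi_3\xi/k$. Hence

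$$|V-k\mathbf e_3|^2=\xi_3^2=k(V_3-k),$$

which leaves at most two values of $k$.

Suppose that $V'\ne0$. Then $k$ determines $\xi$ up to sign, so two of the three vectors agree up to sign. The third is then zero or has twice their velocity, which is impossible.

Suppose that $V'=0$. Then each vector is either horizontal of length $V_3$, or equal to $\pm V_3\mathbf e_3/2$. If one is vertical, then comparing third components shows that another is too. Then all three are vertical, which is impossible because $\pm1\pm1\ne\pm1$. ∎

We now fix $\theta_0$ small enough for Lemma 6.4, and small in terms of $c_1$ and $C_0$.

**Lemma 6.5.** *Let $\|u_k\|_{X_{\alpha_k}}\le1$ for $k=1,2,3$.*

1. *If $\lambda_{\alpha_2}\sim\lambda_{\alpha_3}\sim\lambda$ and $\lambda_{\alpha_1}=\mu\le2^{-6}\lambda_{\alpha_2}$, then for every $z_0$,*
$$\iint\Big\langle\frac{z-z_0}\mu\Big\rangle^{-2}|u_1||u_2||u_3|\lesssim\mu^{3/2}\lambda^{-1}.$$
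2. *If the blocks are as in Lemma 6.4(1), with frequencies $\sim\lambda$, then $\iint|u_1||u_2||u_3|\lesssim\lambda^{1/2}$.*

*Proof.* If $\alpha_1=0$ in (1), use the $L^\infty$ norm of $u_1$ and the $LE$ norms of $u_2,u_3$. Otherwise we may assume that the $u_k$ are waves of size $1$. In (2), set $\mu=\lambda$ and relabel so that the separated velocities are $v_{\alpha_1}$ and $v_{\alpha_2}$. In (1), these two velocities differ by at least $\lambda_{\alpha_2}/4$.

For $k=1,2$, apply Lemma 6.3 with the single bump $\tilde\varphi_{\alpha_k}$. This gives packets $U_k$ with

$$|U_k|\lesssim\mathsf A|u_k|,\qquad|u_k-U_k|\lesssim\mathsf A(\mathbf 1_{\Omega_k}|u_k|).$$

By Lemma 6.2, $\||U_1||U_2|\|_{L^2L^2}\lesssim\mu\lambda^{-1/2}$. The $L^2L^2$ norm of $u_3$, with the weight included in case (1), is $O(\mu^{1/2}\lambda^{-1/2})$. This bounds the contribution of $|U_1||U_2|$.

The remaining terms are averages of integrals over $\Omega_1$ or $\Omega_2$. On a unit slab of $\Omega_k$, put the translate of $u_1$ in $L^\infty$ and the other two factors in $LE$. The result is

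$$O\big(\mu^{3/2}\lambda^{-1}(1+\|a_k\|_{\mathcal G})^{-1}\big),$$

and there are $O(1+\|a_k\|_{\mathcal G})$ such slabs. ∎

### 6.3. Balanced interactions

Let $\alpha,\beta,\gamma$ be as in Lemma 6.4, and let $\lambda=\lambda_\alpha$. Let $\mathcal B(u,u')$ be the bilinear multiplier whose output from frequencies $\xi,\eta$ is

$$(\iota_\beta|\xi|-\iota_\gamma|\eta|)\,\tilde\varphi_\beta(\xi)\tilde\varphi_\gamma(\eta)\,\Pi_\alpha(\xi+\eta)\big[i(\xi+\eta)\times(\hat u(\xi)\times\hat u'(\eta))\big].$$

Then $\Pi_\alpha\mathcal N(\Pi_\beta u,\Pi_\gamma u')=\mathcal B(\Pi_\beta u,\Pi_\gamma u')$.

**Lemma 6.6.** *We have $\|\mathcal B(u,u')\|_{Y_\alpha}\lesssim\lambda^{5/2}(\log\lambda)\|u\|_{X_\beta}\|u'\|_{X_\gamma}$.*

*Proof.* We may assume that $u,u'$ are waves of size $1$. In case (1) of Lemma 6.4, use $|\mathcal B(u,u')|\lesssim\lambda^2\mathsf A(|u|,|u'|)$ and Lemma 6.5(2). We now treat case (2).

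*Step 1: Decomposition.* Let

$$d(\xi,\eta)^2=\xi_3^2+\eta_3^2+(|\xi|-|\eta|)^2 .$$

The horizontal part of $v(\xi)$ is $\xi_3\xi'/|\xi|$, and the angle between $\xi'$ and $\eta'$ is close to $2\pi/3$. So the horizontal part of $v(\xi)-v(\eta)$ has length $\sim|\xi_3|+|\eta_3|$. Its vertical part is $|\xi|-|\eta|+O(|\xi_3|+|\eta_3|)$. Therefore

$$|v(\xi)-v(\eta)|\sim d(\xi,\eta).$$

Split $\mathcal B$ smoothly into a piece with $d\lesssim1$ and $O(\log\lambda)$ pieces $\mathcal B_\theta$ with $d\sim\theta\lambda$, where $\lambda^{-1}\le\theta\lesssim1$. The symbol of $\mathcal B_\theta$ is smooth at scale $\theta\lambda$. It has size $O(\theta\lambda^2)$, because of the factor $|\xi|-|\eta|$.

By Cauchy–Schwarz in frequency, a symbol bounded by $N$ and supported in $|\xi|\lesssim\lambda$ gives an operator $L^2\times L^2\to L^2$ of norm

$$O(N\lambda^{3/2}). \tag{6.2}$$

This handles the piece with $d\lesssim1$, whose symbol is $O(\lambda)$. It remains to prove $\|\mathcal B_\theta(u,u')\|_{Y_\alpha}\lesssim\lambda^{5/2}$.

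Apply Lemma 6.3 to $u$ and $u'$ with $\rho=c\theta\lambda$, for a small constant $c$. With the resulting cutoffs $\zeta_1,\zeta_2$, write

$$\mathcal B_\theta(u,u')=\mathcal B_\theta(\zeta_1u,\zeta_2u')+\mathcal B_\theta((1-\zeta_1)u,u')+\mathcal B_\theta(\zeta_1u,(1-\zeta_2)u').$$

*Step 2: The removed slabs.* Let $u_S$ be the restriction of $(1-\zeta_1)u$ to a unit slab $S$ centered at $z_0$. Commuting $z-z_0$ through $\mathcal B_\theta$ differentiates the symbol in $\xi_3$, which does not increase its size. By (6.2), at each time,

$$\|\langle z-z_0\rangle\mathcal B_\theta(u_S,u')\|_{L^2}\lesssim\theta\lambda^{7/2}\|u_S\|_{L^2}.$$

The $LE$ bound for test functions gives $\|f\|_{Y_\alpha}\lesssim\lambda^{-1/2}\|\langle z-z_0\rangle f\|_{L^2L^2}$. The slab count in Lemma 6.3 gives

$$\sum_S\|u_S\|_{L^2L^2}\lesssim\theta^{-1}\lambda^{-1/2}.$$

Thus the second term is $O(\lambda^{5/2})$ in $Y_\alpha$. The third is treated in the same way.

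*Step 3: The main term.* Use a lattice partition of unity by bumps of radius $\rho$ to write

$$\mathcal B_\theta(\zeta_1u,\zeta_2u')=\sum\mathcal B_\theta(U_Q,U'_{Q'}),$$

where the sum is over those $Q\times Q'$ that meet the support of the symbol. We need three facts.

- For small $c$, each pair satisfies the hypothesis of Lemma 6.2, with velocities at distance $\sim\theta\lambda$.
- Only $O(\theta^{-2})$ balls $Q$ and $Q'$ occur, since $|\xi_3|,|\eta_3|\lesssim\theta\lambda$.
- Each output frequency arises from $O(\theta^{-1})$ pairs. Indeed, $\xi+\eta$ is nearly horizontal and of length $\sim\lambda$. Once it is fixed, the conditions $|\xi_3|\lesssim\theta\lambda$ and $|(\xi-\eta)\cdot(\xi+\eta)|\lesssim\theta\lambda^2$ confine $\xi$ to an $O(\theta\lambda)$ neighborhood of a line.

By (6.1) with $N\lesssim\theta^{-2}$, the quantities $\mathcal M$ of Lemma 6.2 have sum $O(\theta^{-2})$ over all pairs. Plancherel's theorem and Lemma 6.2 now give

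$$\begin{aligned}\|\mathcal B_\theta(\zeta_1u,\zeta_2u')\|_{L^2L^2}^2&\lesssim\theta^{-1}(\theta\lambda^2)^2\sum\sup_y\iint|U_Q|^2|(U'_{Q'})^y|^2\\&\lesssim\theta^{-1}\cdot\theta^2\lambda^4\cdot\theta\lambda\cdot\theta^{-2}=\lambda^5 .\end{aligned}$$

Since $T\le1$, the $L^2L^2$ norm controls the $Y_\alpha$ norm. ∎

### 6.4. Bounds for the coefficients and the paralinearization error

**Proposition 6.7.** *Let $\lambda=\lambda_\alpha\ge2^{20}$.*

1. *If $\tilde b\in X^{s_0}$ and $\lambda/8\le\lambda_\beta\le8\lambda$, then*
$$\lambda\iint\big(|P_{\ll\lambda}\tilde b|+|\nabla P_{\ll\lambda}\tilde b|\big)|U|^2\lesssim\|\tilde b\|_{X^{s_0}}\|U\|_{X_\beta}^2 . \tag{6.3}$$
2. *For an admissible pair and $\sigma\ge0$,*
$$\lambda^\sigma\|F_\alpha\|_\alpha^*\lesssim\lambda^{-\kappa}\|b\|_{X^{s_0}}\|u\|_{X^\sigma}. \tag{6.4}$$

*Proof.* For (1), use $|\nabla\Pi_\gamma\tilde b|\lesssim\lambda_\gamma\mathsf A|\Pi_\gamma\tilde b|$, then (2.4) and Lemma 6.5(1). The block $\gamma$ contributes $O(\lambda_\gamma^{5/2}\|\tilde b\|_\gamma\|U\|_{X_\beta}^2)$, which is summable.

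For (2), we first show that

$$\|\Pi_\alpha\mathcal N(\Pi_\beta u,\Pi_\gamma u')\|_\alpha^*\lesssim\lambda\min(\lambda,\lambda_\beta,\lambda_\gamma)^{3/2}(\log\lambda)\|u\|_\beta\|u'\|_\gamma . \tag{6.5}$$

By symmetry assume $\lambda_\gamma\le\lambda_\beta$. If $\lambda_\beta\sim\lambda$, we may use the weights $\chi_j=\chi_{\lambda_\beta,j}$ in the norm on the left. There are three cases in which the left side is nonzero.

*The frequencies are within a factor $2^{10}$.* The kernel bounds for $\mathcal B$ and (2.3) give

$$|\chi_j\mathcal B(\Pi_\beta u,\Pi_\gamma u')-\mathcal B(\chi_j\Pi_\beta u,\Pi_\gamma u')|\lesssim\mathsf A(|\chi_j\Pi_\beta u|,|\Pi_\gamma u'|).$$

Estimate the right side in $L^1L^2$ by Bernstein's inequality, at a cost $\lambda^{3/2}$. Then apply Lemma 6.6 and sum in $j$.

*We have $\lambda_\gamma\ll\lambda_\beta\sim\lambda$.* Use (3.2), and move $\chi_j$ onto $\Pi_\beta u$. Expand $\Pi_\gamma u'$ by (2.4) and apply Lemma 6.5(1). The resulting factor is $\lambda^2\cdot\lambda_\gamma^{3/2}\lambda^{-1}$.

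*We have $\lambda\ll\lambda_\beta\sim\lambda_\gamma$.* Use (3.2), and expand $\Pi_\beta u$ by (2.4). Note that

$$\chi_{\lambda,j}\chi_{\lambda_\beta,i}\le c_{ij}\langle z/\lambda-j\rangle^{-2},\qquad\sum_jc_{ij}\lesssim\lambda_\beta/\lambda .$$

Apply Lemma 6.5(1) with the test function as $u_1$. The resulting factor is $\lambda^2\cdot\lambda^{3/2}\lambda_\beta^{-1}\cdot\lambda_\beta/\lambda=\lambda^{5/2}$.

This proves (6.5). Now expand $F_\alpha$ into blocks $\beta$ of $b$ and $\gamma$ of $u$. In case (I), the terms have $\lambda_\beta\sim\lambda_\gamma\gtrsim\lambda$. In case (II), there are also terms with $\lambda_\gamma\lesssim\lambda_\beta\sim\lambda$. Summing (6.5) gives the factor $\lambda^{5/2-s_0}\log\lambda\lesssim\lambda^{-\kappa}$ in case (I) for all $\sigma\ge0$, and in case (II) for $\sigma=0$. ∎

**Convention.** Case (II) is needed only for $\sigma=0$; see Section 5.3. In Propositions 5.2 and 6.7(2), and in the next section, it is understood that $\sigma=0$ in case (II).

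## 7. Analysis of the paralinearized system

We prove Proposition 5.2. Constants may depend on $b_*$, $s$ and $\sigma$, and depend on $\nu$ only where indicated. The parameters are chosen in the order

$$\epsilon\ \to\ R_0\ \to\ \nu\ \to\ \Lambda\ \to\ T .$$

Write $u_\alpha=\Pi_\alpha u$, and define

$$\mathcal D(R_0)=\sum_{\alpha\ne0}\lambda_\alpha^{2\sigma+1}\|u_\alpha\|^2_{L^2L^2(|z|\le R_0)}.$$

### 7.1. Reduction to local smoothing in a slab

**Lemma 7.1.** *There are $R_0$ and $C_1$, independent of $\nu$, such that for large $\nu$ and small $T$,*

$$\|u\|_{X^\sigma}^2\le C_1\big(\|u(0)\|_{\ell^1H^\sigma}^2+\mathcal D(R_0)\big).$$

*Proof.* *Step 1: Smallness away from a slab.* By (5.1), (2.6) and $T\le\nu^{-2}$,

$$\|b-\bar b_{\nu'}\|_{X^{s_0}}\lesssim(\nu')^{-\kappa}\qquad\text{for all }\nu'\le\nu .$$

In particular, $\|b\|_{X^{s_0}}+\|a_\lambda\|_{\mathcal G}\lesssim1$.

For fixed $\nu'$, the functions $|P_{\ll\lambda}\bar b_{\nu'}|+|\nabla P_{\ll\lambda}\bar b_{\nu'}|$ have a majorant in $\mathcal G$ independent of $\lambda$. Apply (6.3) to $b-\bar b_{\nu'}$, and bound the contribution of the tail of this majorant by the $LE$ norm. For every $\epsilon>0$, all $\nu\ge\nu(\epsilon)$ and $\lambda/8\le\lambda_\beta\le8\lambda$, we obtain

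$$\lambda\iint(|a_\lambda|+|\nabla a_\lambda|)|U|^2\le\epsilon^2\|U\|_{X_\beta}^2+C_\epsilon\lambda\|\langle z\rangle^{-3}U\|_{L^2L^2}^2 . \tag{7.1}$$

*Step 2: One localized block.* Let $\lambda=\lambda_\alpha\ge2^{20}$ and $U=\chi_{\lambda,j}u_\alpha$. By (3.6), $U$ is a wave with coefficient $a_\lambda$. Its source obeys

$$|f|\lesssim\chi_{\lambda,j}\big(|\mathcal C_\alpha(a_\lambda,u)|+|F_\alpha|\big)+\mathsf A|U|,$$

where the last term comes from $[r_\alpha(D),\chi_{\lambda,j}]$.

Let $A<\infty$ be the size of this wave, and let $E^2=\|U\|_{L^\infty L^2}^2+\lambda\|U\|_{LE}^2$. Applying (7.1) to all translates of $U$, with a fixed small $\epsilon$, gives

$$A\lesssim E+\|f\|_{Y_\alpha}.$$

Next, use Lemma 6.1 with $\phi=1$ and with $\phi'(z)=\mathbf 1_{|z-z_0|\le1}$. The vertical component of $v_\alpha$ has absolute value at least $\lambda/2$. The error containing $\rho|\nabla\phi|$ is at most $2C_0\theta_0\lambda\|U\|_{LE}^2$, and is absorbed after taking the supremum in $z_0$. By (7.1),

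$$E^2\lesssim\|U(0)\|_{L^2}^2+\|f\|_{Y_\alpha}A+\epsilon^2A^2+C_\epsilon\lambda\|\langle z\rangle^{-3}U\|_{L^2L^2}^2 .$$

With a second, smaller fixed $\epsilon$, these two inequalities give

$$\|U\|_{X_\alpha}\le A\lesssim\|U(0)\|_{L^2}+\|f\|_{Y_\alpha}+\lambda^{1/2}\|\langle z\rangle^{-3}U\|_{L^2L^2}. \tag{7.2}$$

*Step 3: Summation.* Note that

$$\sum_j\|\langle z\rangle^{-3}\chi_{\lambda,j}u_\beta\|_{L^2L^2}\lesssim\|\langle z\rangle^{-1}u_\beta\|_{L^2L^2}.$$

To estimate $\mathcal C_\alpha$, use (3.5) and Cauchy–Schwarz with weight $|\nabla a_\lambda|$. Apply (6.3) to the test function and (7.1) to the other factor. For any $\epsilon>0$ and large $\nu$,

$$\|\mathcal C_\alpha(a_\lambda,u)\|_\alpha^*\lesssim\sum_{\lambda_\beta\sim\lambda}\big(\epsilon\|u\|_\beta+C_\epsilon\lambda^{1/2}\|\langle z\rangle^{-1}u_\beta\|_{L^2L^2}\big).$$

For $\lambda_\alpha\ge\Lambda$, sum (7.2) and use (6.4). For $\lambda_\alpha<\Lambda$, use (2.6) and (3.3). Splitting the weighted norms at $|z|=R_0$, we find

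$$\|u\|_{X^\sigma}\lesssim\|u(0)\|_{\ell^1H^\sigma}+C_\epsilon\mathcal D(R_0)^{1/2}+\big(\epsilon+C_\epsilon R_0^{-1/2}+\Lambda^{-\kappa}+C_\Lambda T\big)\|u\|_{X^\sigma}.$$

The last term is absorbed by choosing the parameters in the stated order. ∎

### 7.2. Local smoothing in a slab

**Lemma 7.2.** *For fixed $R_0$, large $\nu$ and $\Lambda\ge2^{30}\nu$,*

$$\mathcal D(R_0)\le C_\nu\|u(0)\|_{H^\sigma}^2+\big(C\nu^{-\kappa}+C_\nu(\Lambda^{-\kappa}+\Lambda^{-1})+C_{\nu,\Lambda}T\big)\|u\|_{X^\sigma}^2 .$$

*Proof.* Write $\bar{\mathbf B}=\bar{\mathbf B}_\nu$. Let $q_\pm$ be given by Proposition 4.3, with a large absolute constant $C_*$.

*Step 1: The energy.* Let $\Sigma\sim1$ be the sum of the squares of the bumps $\varphi_\alpha$ of one sign and of the symbol of $P_1$. Let $O_\alpha$ be the symmetric part of $\operatorname{Op}(q_{\iota_\alpha}\tilde\varphi_\alpha/\Sigma)$. Then

$$O_\pm=\sum_{\iota_\alpha=\pm}\varphi_\alpha(D)O_\alpha\varphi_\alpha(D)$$

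is a symmetric scalar operator. Its symbol lies in $S^{2\sigma}_{1,0}$ and equals $q_\pm$ modulo $S^{2\sigma-1}_{1,0}$ for large $\xi$. We may cut off $\Pi_\pm(\xi)$ smoothly near $\xi=0$. Define

$$\mathcal E=\sum_{\alpha\ne0}\langle O_\alpha u_\alpha,u_\alpha\rangle=\sum_\pm\langle O_\pm\Pi_\pm u,\Pi_\pm u\rangle .$$

Write $\partial_tu=-\mathcal N(\bar{\mathbf B},u)+g$, and correspondingly $\dot{\mathcal E}=\mathcal I_1+\mathcal I_2$. The assumption $u\in C_tH^{\sigma+2}$ justifies the computations below.

*Step 2: The smooth part.* Let

$$P=\tfrac12\big(\bar{\mathbf B}\cdot\nabla\langle D\rangle+\langle D\rangle\bar{\mathbf B}\cdot\nabla\big).$$

It is a skew-symmetric scalar operator with principal symbol $ip$. By (3.4) and the symbolic calculus,

$$\Pi_\pm\mathcal N(\bar{\mathbf B},u)=\pm P\Pi_\pm u+\mathcal R_\pm u .$$

Here $\mathcal R_\pm$ has order one, and its homogeneous principal symbol $\mathsf r_\pm$ is bounded by an absolute constant times $|\nabla\bar{\mathbf B}||\xi|$. With $\Pi=\Pi_++\Pi_-$, it follows that

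$$\mathcal I_1=\operatorname{Re}\langle\operatorname{Op}(\mathsf m)u,u\rangle+O_\nu(\|u\|_{H^\sigma}^2),$$

$$\mathsf m=\sum_\pm\Big(\pm\{p,q_\pm\}\Pi_\pm-2q_\pm\,\Pi\operatorname{Re}(\Pi_\pm\mathsf r_\pm)\Pi\Big),$$

where $\operatorname{Re}$ of a matrix is its Hermitian part.

For every divergence-free $u$, integration by parts gives

$$\operatorname{Re}\langle\mathcal N(\bar{\mathbf B},u),u\rangle=\operatorname{Re}\langle u\cdot\nabla(\nabla\times\bar{\mathbf B}),u\rangle=O_\nu(\|u\|_{L^2}^2).$$

The first-order symbol $\sum_\pm\Pi\operatorname{Re}(\Pi_\pm\mathsf r_\pm)\Pi$ must therefore vanish. So the terms of $\mathsf m$ containing $\mathsf r_\pm$ add up to $O(|q_+-q_-||\nabla\bar{\mathbf B}||\xi|)$. By (4.2), for large $\xi$,

$$\mathsf m\le-\mathbf 1_{|z|\le R_0+1}|\xi|^{2\sigma+1}\Pi .$$

Let $\phi(z)$ be a cutoff equal to $1$ for $|z|\le R_0$ and supported in $|z|\le R_0+1$. For a small $c>0$ independent of $\nu$, the operator

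$$-\operatorname{Op}(\mathsf m)-c\sum_{\alpha\neq0}\lambda_\alpha^{2\sigma+1}\Pi_\alpha\phi^2\Pi_\alpha$$

has a nonnegative principal symbol. The sharp Gårding inequality for systems [LN] yields

$$\int_0^T\mathcal I_1\,dt\le-c\,\mathcal D(R_0)+C_\nu T\|u\|_{X^\sigma}^2 . \tag{7.3}$$

*Step 3: The rough part.* We have $\mathcal I_2=2\operatorname{Re}\sum_{\alpha\neq0}\langle\Pi_\alpha g,O_\alpha u_\alpha\rangle$. By (3.2) and (3.3), the blocks with $\lambda_\alpha<\Lambda$ contribute at most $C_{\nu,\Lambda}T\|u\|_{X^\sigma}^2$ to $\int|\mathcal I_2|\,dt$.

For $\lambda=\lambda_\alpha\ge\Lambda$, put $\tilde a=P_{\ll\lambda}(b-\bar b_\nu)$. Then

$$\Pi_\alpha g=-i\tilde a\cdot r_\alpha(D)u_\alpha-\mathcal C_\alpha(\tilde a,u)+F_\alpha .$$

By the last assertion of Proposition 4.3, $O_\alpha$ has a kernel $K(x,x-y)$ with

$$|K(x,y)|+|\nabla_xK(x,y)|\lesssim_N\lambda^{2\sigma+3}\langle\lambda y\rangle^{-N},$$

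uniformly in $\nu$. Thus $\lambda^{-2\sigma}O_\alpha$ satisfies (2.1) with $N=1$ and $\rho=\lambda$. Moreover,

$$|[O_\alpha,r_\alpha(D)]U|\lesssim\lambda^{2\sigma+1}\mathsf A|U| .$$

The first term of $\Pi_\alpha g$ enters $\mathcal I_2$ through the operator

$$O_\alpha\tilde a\cdot r_\alpha-r_\alpha\cdot\tilde aO_\alpha=[O_\alpha,\tilde a]\cdot r_\alpha+\tilde a\cdot[O_\alpha,r_\alpha]+[\tilde a,r_\alpha]O_\alpha .$$

Using also (3.5), the first two terms of $\Pi_\alpha g$ contribute at most

$$C\lambda^{2\sigma+1}\sum_{\lambda/8\le\lambda_\beta\le8\lambda}\sup_y\iint(|\tilde a|+|\nabla\tilde a|)|u_\beta^y|^2 .$$

We bound this by (6.3) and (5.1), and the contribution of $F_\alpha$ by (6.4). Hence

$$\int_0^T|\mathcal I_2|\,dt\le\big(C\nu^{-\kappa}+C\Lambda^{-\kappa}+C_{\nu,\Lambda}T\big)\|u\|_{X^\sigma}^2 . \tag{7.4}$$

*Step 4: Boundary terms.* Clearly $\mathcal E(0)\le C_\nu\|u(0)\|_{H^\sigma}^2$. Since $q_\pm\ge0$, Gårding's inequality gives $\mathcal E(T)\ge-C_\nu\|u(T)\|_{H^{\sigma-1/2}}^2$. By (3.3),

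$$\|u(T)\|_{H^{\sigma-1/2}}^2\lesssim\|u(0)\|_{H^\sigma}^2+(\Lambda^{-1}+C_\Lambda T)\|u\|_{X^\sigma}^2 .$$

Combining these bounds with (7.3) and (7.4) proves the lemma. ∎

### 7.3. Proof of Proposition 5.2

Take $R_0$ and $C_1$ from Lemma 7.1, and insert the bound of Lemma 7.2. Choose $\nu$ large, then $\Lambda$ large, and then $T_\nu$ small, so that the coefficient of $\|u\|_{X^\sigma}^2$ on the right is at most $1/2$. This proves Proposition 5.2, and completes the proof of Theorems 5.1 and 1.1. ∎

## 8. Proof of nonexistence

### 8.1. Amplified wave packets

**Lemma 8.1.** *Let $s>3/2$ and $0<\delta<1$. Let $\mathring{\mathbf B}\in\mathbf e_3+C_c^\infty$ be divergence-free and nowhere zero. Suppose that $p=p_{\mathring{\mathbf B}}$ has a bicharacteristic $(X,\Xi)$ on $[0,\tau_0]$ with $p=0$, $|\Xi(0)|=1$ and $|\Xi(\tau_0)|>\Gamma$.*

*Then for small $h>0$ there are smooth real divergence-free fields $\mathbf B_h(t)$, $0\le t\le h\tau_0$, and $\psi_h$, with $\mathbf B_h-\mathbf e_3$ and $\psi_h$ supported in a fixed compact set. As $h\to0$, they satisfy the following.*

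1. *We have $\|\mathbf B_h(0)-\mathring{\mathbf B}\|_{\ell^1H^s}\le C_s\delta$ and $\|\mathbf B_h-\mathring{\mathbf B}\|_{L^\infty C^1}\to0$.*
2. *We have $\|\nabla^2\mathbf B_h\|_{L^1L^\infty}\to0$, and $\mathbf B_h$ solves (E-MHD) with an error $E_h$ satisfying $\|E_h\|_{L^1L^2}=o(h^s)$.*
3. *We have $\|\psi_h\|_{L^2}\to1$, $\|\psi_h\|_{H^{-s}}\le2(h/\Gamma)^s$ and $\langle\mathbf B_h(h\tau_0)-\mathbf e_3,\psi_h\rangle=(\delta+o(1))h^s$.*

*Proof.* *Step 1: The phase.* Near $X(0)$, choose $\Phi_0$ with $\mathring{\mathbf B}\cdot\nabla\Phi_0=0$ and $\nabla\Phi_0(X(0))=\Xi(0)$. Continue it as a local first integral along the field lines.

The bicharacteristics starting on the graph of $\nabla\Phi_0$ project to the flow of the smooth vector field $|\nabla\Phi_0|\mathring{\mathbf B}$. They therefore have no caustics near $X$ for $0\le\tau\le\tau_0$.

By continuity, the same holds for the initial phase $\Phi_0+\epsilon\,\mathring{\mathbf B}(X(0))\cdot x$ with small $\epsilon>0$. On a thin tube of bicharacteristics we obtain a smooth solution of

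$$\partial_\tau\Phi+p(x,\nabla\Phi)=0 .$$

It satisfies $p(x,\nabla\Phi)>0$, with $|\nabla\Phi|<2$ at $\tau=0$ and $|\nabla\Phi|>\Gamma$ at $\tau=\tau_0$.

*Step 2: The amplitude.* Let $\tilde{\mathbf B}(t)$ be the Taylor polynomial in $t$, of degree $N>s$, of the formal solution with data $\mathring{\mathbf B}$. It solves (E-MHD) with a compactly supported error $O(t^N)$.

Put $t=h\tau$, and consider the linearized equation for a vector potential:

$$h\partial_\tau\mathbf A+h^2\big[(\nabla\times\nabla\times\mathbf A)\times\tilde{\mathbf B}+(\nabla\times\tilde{\mathbf B})\times(\nabla\times\mathbf A)\big]=0 .$$

The principal symbol of its spatial part is $\mathbf A\mapsto(|\xi|^2\mathbf A-(\xi\cdot\mathbf A)\xi)\times\mathring{\mathbf B}$. Its eigenvalues $0,\pm ip$ are distinct on the tube.

Geometric optics [La] therefore gives $\mathbf A=e^{i\Phi/h}(\mathbf A_0+h\mathbf A_1)$, which solves the equation up to $h^2e^{i\Phi/h}$ times an amplitude bounded in $C^\infty$. Here $\mathbf A_0$ is an eigenvector for $ip$, whose scalar coefficient solves a linear homogeneous ODE along the bicharacteristics. The corrector $\mathbf A_1$ is then found algebraically. We take $\mathbf A_0\neq0$ supported in the tube, and initially in a unit ball.

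Let $u_h=\operatorname{Re}(h\nabla\times\mathbf A)$, normalized so that $\|u_h(0)\|_{L^2}\to1$. Then

$$|\nabla^ku_h|\lesssim h^{-k},\qquad\|\partial_tu_h+\mathcal N(\tilde{\mathbf B},u_h)\|_{L^1L^2}=O(h).$$

The $L^2$ energy estimate gives $\|u_h(h\tau_0)\|_{L^2}\to1$.

*Step 3: Conclusion.* Set

$$\mathbf B_h=\tilde{\mathbf B}+\delta h^su_h,\qquad\psi_h=u_h(h\tau_0).$$

The error is $O(h^{N+1}+h^{s+1}+h^{2s-1})=o(h^s)$ in $L^1L^2$. Also $\|\nabla^2\mathbf B_h\|_{L^1L^\infty}=O(h+h^{s-1})$. This proves (2).

By nonstationary phase, up to rapidly decaying errors, $u_h(0)$ has frequencies $|\xi|\le2/h$ and $\psi_h$ has frequencies $|\xi|\ge\Gamma/h$. For functions supported in a unit ball, the $\ell^1H^s$ and $H^s$ norms are equivalent. This proves (1) and (3). ∎

### 8.2. Proof of Theorem 1.2

*Step 1: Small backgrounds with large amplification.* Let $\mathbf a\in C_c^\infty(\mathbb R^2;\mathbb R^2)$ be divergence-free and equal to $(-x^1,x^2)$ near $0$. Let $\phi\in C_c^\infty(1,2)$ have integral $1$. Define

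$$g_{\mu,L}(x)=\frac1{\mu L}\,\phi(z/L)\,(\mathbf a(\mu x'),0).$$

For a finite sum $\mathring{\mathbf B}=\mathbf e_3+\sum c_kg_{\mu_k,L_k}$, the $z$-axis carries a bicharacteristic with $\Xi=(\Xi_1,0,0)$ and $p=0$. Along it,

$$\frac d{dz}\log\Xi_1=\sum_kc_kL_k^{-1}\phi(z/L_k).$$

So the frequency is multiplied by $\exp\sum c_k$.

If $q>1$, then $\|g_{1,L}\|_{\ell^qH^s}\lesssim L^{1/q-1}$. We use a single term $c\,g_{1,L}$, with $c$ large and then $L$ large.

If $q=1$, note that $g_{\mu,\mu}$ is supported in a slab of width $\mu$, and that $\|\nabla^kg_{\mu,\mu}\|_{L^2}\lesssim\mu^{k-5/2}$. Hence

$$\|P_\lambda g_{\mu,\mu}\|_{\ell^1H^{5/2}}\lesssim\min(\lambda/\mu,\mu/\lambda),\qquad\Big\|\sum_kc_kg_{2^k,2^k}\Big\|_{\ell^1H^{5/2}}\lesssim\|c\|_{\ell^2}.$$

We take $c_k=1/k$ for $k_1\le k\le k_2$, with $k_1$ large and then $k_2$ large.

In both cases, we obtain backgrounds arbitrarily close to $\mathbf e_3$ in $\ell^qH^s\cap C^1$ to which Lemma 8.1 applies with an arbitrarily large $\Gamma$.

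*Step 2: The datum.* Let $\delta_n=c\,2^{-n}\min(\epsilon,1)$ with $c$ small. Choose $\Gamma_n$ with $\delta_n\Gamma_n^s\ge4n$, and a corresponding background within $\delta_n$ of $\mathbf e_3$. Apply Lemma 8.1 with $\delta=\delta_n$ and with a very small $h=h_n$.

We obtain $\mathbf B_n,E_n,\psi_n$ and a final time $t_n\le1/n$, such that

$$\|\nabla^2\mathbf B_n\|_{L^1L^\infty}\le1,\qquad\|\nabla\mathbf B_n\|_{L^\infty L^2}\lesssim1,\qquad\|E_n\|_{L^1L^2}\le\delta_nh_n^s/n,$$

$$\|\psi_n\|_{L^2}\le2,\qquad\langle\mathbf B_n(t_n)-\mathbf e_3,\psi_n\rangle\ge\tfrac34\delta_nh_n^s .$$

Translate these fields so that $\mathbf B_n-\mathbf e_3$ and $\psi_n$ are supported in $B(x_n,R_n)$. Here we take $R_n\ge\delta_n^{-1}h_n^{-s}$, and choose the centers so that the balls $B(x_n,2R_n)$ are disjoint. Set

$$\mathbf B_0=\mathbf e_3+\sum_n(\mathbf B_n(0)-\mathbf e_3).$$

This field is smooth and divergence-free, and satisfies the required smallness bound. It is nontrapping, since $|\mathbf B_0-\mathbf e_3|\le1/4$.

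*Step 3: Contradiction.* Suppose that $\mathbf B\in\mathbf e_3+L^\infty([0,T];H^s)$ is a solution with this datum. It is bounded, and $\mathbf B-\mathbf e_3$ is weakly continuous in $H^s$. For large $n$, the difference $w=\mathbf B-\mathbf B_n$ solves

$$\partial_tw+\nabla\times((\nabla\times w)\times\mathbf B)+\nabla\times((\nabla\times\mathbf B_n)\times w)=-E_n\quad\text{on }[0,t_n].$$

Let $\phi_n$ be a cutoff equal to $1$ on $B(x_n,R_n)$ and supported in $B(x_n,2R_n)$, with $|\nabla\phi_n|\lesssim R_n^{-1}$. Then $\phi_nw(0)=0$.

Since $w\in L^\infty H^1$ and $\partial_tw\in L^\infty H^{-1}$, we may test the equation with $\phi_n^2w$. The term containing two curls of $w$ vanishes, and we get

$$\frac12\frac d{dt}\|\phi_nw\|_{L^2}^2=-\int((\nabla\times w)\times\mathbf B)\cdot(\nabla\phi_n^2\times w)-\int\big(w\cdot\nabla(\nabla\times\mathbf B_n)+E_n\big)\cdot w .$$

The last integrand is supported where $\phi_n=1$. Grönwall's inequality gives

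$$\|\phi_nw(t_n)\|_{L^2}\lesssim t_nR_n^{-1}+\|E_n\|_{L^1L^2}\lesssim\delta_nh_n^s/n,$$

with constants depending on $\mathbf B$ but not on $n$.

For large $n$, therefore, $\langle\mathbf B(t_n)-\mathbf e_3,\psi_n\rangle\ge\frac12\delta_nh_n^s$. By Lemma 8.1(3),

$$\|\mathbf B(t_n)-\mathbf e_3\|_{H^s}\ge\tfrac14\delta_n\Gamma_n^s\ge n .$$

This contradicts $\mathbf B-\mathbf e_3\in L^\infty H^s$. ∎

**Remark 8.2 (Trapping).** In cylindrical coordinates $(r,\vartheta,z)$, let

$$\mathring{\mathbf B}=\nabla\Psi\times\nabla\vartheta+g\nabla\vartheta .$$

Take $\Psi(r,z)$ equal to $r^2/2$ outside a compact subset of $\{r>0\}$, with a nondegenerate saddle point. Take $g(r,z)\in C_c^\infty(\{r>0\})$ nonzero on the critical set of $\Psi$ in $\{r>0\}$.

Then $\mathring{\mathbf B}\in\mathbf e_3+C_c^\infty$ vanishes nowhere and has a hyperbolic closed field line. So Lemma 8.1 applies with every $\Gamma$. By the energy estimate of Step 3, for any $s>3/2$ and $K,T>0$, there are data arbitrarily close to $\mathring{\mathbf B}$ in $\ell^1H^s$ that have no solution with $\|\mathbf B-\mathbf e_3\|_{L^\infty([0,T];H^s)}\le K$. The conclusion of Theorem 5.1 thus fails at $\mathring{\mathbf B}$ for every $s$.
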